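\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\of}{\mathcal O}
\newcommand{\mA}{\mathcal A}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mJ}{\mathcal J}
\newcommand{\mP}{\mathcal P}
\newcommand{\mT}{\mathcal T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\tP}{\widetilde P}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
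\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[Modular $E_8$-bundles on hyperk\"ahler fourfolds]{Modular $E_8$-bundles on hyperk\"ahler fourfolds and a symplectic variety of dimension 42}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct stable modular principal $E_8$-bundles on every hyperk\"ahler manifold of K3$^{[2]}$-type. They are unobstructed and depend on 42 parameters. On the compactified Jacobian of a very general double plane, they fill a component of the moduli space which is birational to a primitive symplectic variety with $b_2\geq 24$, and to no hyperk\"ahler manifold. The bundles come from the del Pezzo threefolds of degree one containing the double plane.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we show that modular bundles on hyperk\"ahler fourfolds can have a moduli space lying outside the birational class of every hyperk\"ahler manifold. Moduli of sheaves on K3 and abelian surfaces account for all known hyperk\"ahler deformation types. The work of Verbitsky \cite{ver} and O'Grady \cite{og22} raised the hope that replacing the surface by a higher-dimensional hyperk\"ahler manifold would give further examples, perhaps singular ones.

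On a fourfold of K3$^{[2]}$-type, the sheaves to use are the \emph{modular} ones, whose discriminant is proportional to the second Chern class of the fourfold. Fatighenti \cite{fat} found non-rigid examples among the Schur functors of O'Grady's rigid bundle of rank 4, see also \cite{fo}. Since then, several moduli spaces have been identified. They are of K3$^{[2]}$-type in the work of Markman \cite{mar}, of OG10 type in that of Bottini \cite{bot}, and of K3$^{[a^2+1]}$-type in that of O'Grady \cite{og26}, who works with principal $PGL_r$-bundles. Other non-rigid examples were built by Guo and Liu \cite{gl}. On the singular side, Liu, Liu and Xu \cite{llx} obtained from cubic fivefolds a symplectic variety of dimension 42 with $b_2\geq 24$, and Bottini and Carini \cite{bc} ask whether it has a modular interpretation.

We work with the structure group $E_8$. Our starting point is a K3 double plane $S$, together with a del Pezzo threefold $V$ of degree one having $S$ as an anticanonical divisor. A line in the plane determines a genus 2 curve $C\subset S$ and a del Pezzo surface $\Sigma\subset V$ containing it. Restricting the $E_8$-lattice of $\Sigma$ to $C$ gives a flat $E_8$-bundle on the Jacobian of $C$. We glue these bundles over the compactified Jacobian $X$ of the net of curves $C$, and check that the result is modular. The outcome is the following.

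\begin{theorem}[See Thm \ref{thm:comp}, Cor \ref{cor:all}, Prop \ref{prop:bir}, Thm \ref{thm:model}]\label{main}
Let $X'$ be any hyperk\"ahler manifold of K3$^{[2]}$-type, and $\omega$ a K\"ahler class orthogonal to no non-zero element of $\NS(X')$. There is a principal $E_8$-bundle $E$ on $X'$ whose adjoint bundle $\mF$, of rank 248, is $\omega$-slope-stable and modular. One has $c_2(E)=\frac13c_2(X')$ and
\[
h^p(X',\mF)=\begin{cases}42 & (p=1,3)\\ 0 & \textrm{otherwise}.\end{cases}
\]
In particular, the moduli space of $E_8$-bundles is smooth of dimension 42 at $E$.

On the compactified Jacobian $X$ of a very general double plane, with a suitable polarization, these bundles fill a dense subset of a component $M$ of the moduli space. This component is birational to a projective, $\QQ$-factorial, terminal, primitive symplectic variety $\overline M$ such that:
\begin{itemize}
\item $\overline M$ has a Lagrangian fibration over $\PP(1^{15},2^6,3)$, whose general fibre is the intermediate Jacobian of a del Pezzo threefold of degree one;
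\item $b_2(\overline M)\geq 24$;
\item $\overline M$ is singular, and it is not birational to any hyperk\"ahler manifold.
\end{itemize}
\end{theorem}

Notice that the obstruction space $H^2(\mF)$ vanishes, exactly as it does on a K3 surface. To our knowledge, $M$ is the first moduli space of modular bundles on a hyperk\"ahler fourfold shown to have a symplectic model but no smooth one. The absence of a hyperk\"ahler model persists on the very general member of infinitely many locally complete families, see Corollary \ref{cor:generic}.

We should also say what is not proved. We find no new smooth deformation type. Moreover, $M$ parametrizes principal bundles, and we do not know whether their adjoint bundles fill a whole component of the moduli space of vector bundles. Finally, we expect $\overline M$ to be deformation equivalent to the variety of \cite{llx}, but we do not establish this.

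Several of our tools are borrowed. The link between $E_8$-bundles, del Pezzo surfaces and intermediate Jacobians was found, for elliptic fibrations, by Friedman--Morgan--Witten \cite{fmw} and Curio--Donagi \cite{cd}, after Kanev \cite{kan}. We use it through the theory of Donagi--Gaitsgory \cite{dg}. Producing modular bundles from Lagrangian subvarieties by a fibrewise Fourier--Mukai transform is the method of \cite{bot,gl}. The integrable system of Fano threefolds containing a K3 surface is due to Iliev--Manivel \cite{im} and Markushevich \cite{mk}, and we compactify it following Sacc\`a \cite{sac}.

\subsection*{Notation}
We work over $\CC$. The group of type $E_8$ is denoted by $G$, with maximal torus $T$, Weyl group $W$ and root lattice $\Lambda$. The form $(\,,)$ identifies $\Lambda$ with its dual. Summing over the 240 roots, one has
\begin{equation}\label{roots}
\sum_\alpha(\alpha,x)^2=60(x,x),\qquad \sum_\alpha(\alpha,x)^4=36(x,x)^2.
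\end{equation}
For a $G$-bundle $E$ we set $c_2(E)=-\frac1{60}\ch_2(\ad E)$. By \eqref{roots}, $\ch_4(\ad E)=6c_2(E)^2$. The Beauville--Bogomolov--Fujiki form is denoted by $q$. A projective symplectic variety is \emph{primitive} if $h^{1,0}=0$ and $h^{2,0}=1$ on a resolution.

\section{The construction}

Let $S=\{w^2=f_6(x_0,x_1,x_2)\}$ be a very general double plane, with polarization $H$ and symplectic form $\sigma_S$. Then $\Pic S=\ZZ H$, and $T_S=H^2_{\rm prim}(S,\QQ)$ is an irreducible Hodge structure of rank 21 with only scalar endomorphisms. Let $P$ be the dual plane. For $\ell\in P$, the preimage $C_\ell\subset S$ of $\ell$ is an integral curve of arithmetic genus 2.

Let $f\colon X\to P$ be the compactified Jacobian of degree 0 of these curves. It is a hyperk\"ahler manifold of K3$^{[2]}$-type, of Picard rank 2, with symplectic form $\sigma_X$ and transcendental part $T_S$. We write $\mA\subset X$ for the open set of line bundles, $P_0\subset\mA$ for the zero section, and $L=c_1(f^*\of(1))$.

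We use the following properties of the Poincar\'e sheaf on $X\times_PX$, see \cite{ar11,ar13}. It is flat over the first factor, with maximal Cohen--Macaulay fibres. It is invertible where one of the two points lies in $\mA$. On $\mA\times_PX$ it is multiplicative in the first variable and trivialized along $P_0$. It induces an isomorphism $\Lie\mA\cong R^1f_*\of_X$, and a non-zero point of $\mA_\ell$ gives an acyclic line bundle on $X_\ell$. Since $P_0$ is Lagrangian, $\sigma_X$ identifies $\Lie\mA$ with $\Omega^1_P$.

Consider now the threefolds
\begin{equation}\label{V}
V_b=\{w^2=f_6+f_4\,y+f_2\,y^2+f_0\,y^3\}\subset\PP(1,1,1,2,3),
\end{equation}
with $f_i$ a form of degree $i$ in $x$. They all contain $S=\{y=0\}$. Up to rescaling $y$, they are parametrized by
\[
b=(f_4:f_2:f_0)\in B:=\PP(1^{15},2^6,3).
\]
A smooth $V=V_b$ is a del Pezzo threefold of degree one, with $b_2=1$ and $h^{2,1}=21$. Projection to $\PP^2$ from the point $o=V\cap\{x=0\}$ is an elliptic fibration. The preimage $\Sigma_\ell$ of $\ell$ is a possibly singular del Pezzo surface of degree one, and $C_\ell\in|-2K_{\Sigma_\ell}|$.

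\subsection*{The cameral cover}
If $f_0\neq0$, a change of $y$ puts \eqref{V} in the form $w^2=y^3+a_4y+a_6$. Let $\mathbb A$ be the vector space of all pairs $(a_4,a_6)$. As $f_6$ is general, a general $b$ gives a general point of $\mathbb A$.

Let $Q\subset\mathbb A\times P$ be the open set where $\Sigma_\ell$ is smooth or has singularities $A_1$, $2A_1$ or $A_2$. Del Pezzo surfaces with rational double points have no local-to-global obstructions, and in degree one all their deformations are Weierstrass sextics. Hence our family is versal for these singularities. Worse singularities occur in codimension 9, so the complement of $Q$ has codimension 3.

Let $\pi\colon\widetilde Q\to Q$ be the normalization of $Q$ in the $W$-cover of markings $\Lambda(-1)\cong K^\perp_\Sigma$ of the smooth fibres. It is connected, because marked surfaces are blow-ups of the plane at eight points. By Brieskorn's theory \cite{slo}, it is locally induced from a smooth pullback of $\mathfrak h'\to\mathfrak h'/W'$. Here $\mathfrak h'$ and $W'$ are the Cartan algebra and Weyl group of the singularities of the fibre. Thus $\widetilde Q$ is smooth, and it is a cameral cover in the sense of \cite{dg}.

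From now until Section 4 we fix a general $b$. Then $P$ is contained in $Q$, and by generic transversality the family over $P$ is still versal. So the restriction $\pi\colon\tP\to P$ is a smooth cameral cover. Its monodromy group is normal in $W$, because $P$ is a general fibre of $Q\to\mathbb A$, and it contains a reflection. Therefore $\tP$ is connected. We write $R_\alpha=R_{-\alpha}\subset\tP$ for the fixed curve of the reflection in $\alpha$.

The branch curve $\Delta\subset P$ has only nodes and cusps. It is dual to the discriminant $D=\{4a_4^3+27a_6^2=0\}$, a curve of degree 12 with 24 cusps and genus 31. By the Pl\"ucker formulae,
\begin{equation}\label{plucker}
\Delta\ \textrm{ has degree } 60,\quad 168 \textrm{ cusps},\quad 1512\textrm{ nodes}.
\end{equation}
Let $Z\subset P$ be the set of $\ell$ such that $C_\ell$ meets the singular locus of $\Sigma_\ell$. Since $S$ is a general member of a base point free system on $V$, the set $Z$ is finite and lies in the smooth locus of $\Delta$.

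On $Q$, and likewise on $P$, we define the sheaves
\[
\EE=(\pi_*\Lambda)^W,\qquad \mT=(\pi_*(\Lambda\otimes\of^*))^W,\qquad \ft^i=(\pi_*(\Lambda\otimes\Omega^i))^W .
\]
The sublattices $A_1$, $2A_1$ and $A_2$ of $\Lambda$ are primitive, so the groups $T^{W'}$ are connected. It follows that $\mT=\ft^0/\EE$ in the analytic topology, and that multiplication by $N$ on $\mT$ is surjective with kernel $\EE/N$.

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item $H^k(Q,\EE/N)=0$ for all $N\geq 1$ and $k\leq2$.
\item $H^1(P,\EE)\cong H^3(V,\ZZ)(1)$ as Hodge structures, and $H^2(P,\EE)\otimes\QQ=0$.
\end{enumerate}
In particular, on $P$ we have $h^0(\ft^0)=h^2(\ft^0)=h^0(\ft^2)=0$ and $h^1(\ft^0)=h^0(\ft^1)=21$. The identity component of $H^1(P,\mT)$ is the intermediate Jacobian $JV$.
\end{lemma}
\begin{proof}
Let $g$ be the family of surfaces over $Q$ or over $P$. By the primitivity just noted, its fibres have no odd integral cohomology, and $R^2g_*\ZZ=\ZZ H\oplus\EE$. As $H^2=1$ on the fibres, the classes $1,H,H^2$ and the trace map give a splitting
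\begin{equation}\label{split}
Rg_*\ZZ\cong\ZZ\oplus\ZZ[-2]\oplus\ZZ[-4]\oplus\EE[-2].
\end{equation}

The total space over $\mathbb A\times P$ is smooth. Solving for $a_6$, we see that the complement of the section $o$ is an iterated affine bundle over the flag variety of $\PP^2$. By the Gysin sequence, the total space has the same integral cohomology groups as $P\times\PP^2$. Removing a subset of codimension 3 does not change cohomology in degrees $\leq4$, so \eqref{split} gives (1).

The total space over $P$, blown up along $o\times P$, is a $\PP^1$-bundle over the blow-up of $V$ at $o$. Hence its third cohomology is $H^3(V,\ZZ)$ and its fourth Betti number is 3. Now \eqref{split} gives (2). The last assertions follow from the Hodge decomposition of $H^k(P,\EE)\otimes\CC=(\Lambda\otimes H^k(\tP,\CC))^W$.
\end{proof}

We recall what we need from \cite[Theorems 4.4 and 6.4]{dg}. A \emph{Higgs bundle} is a $G$-bundle $E$ together with a subbundle $\fc\subset\ad E$ of centralizers of regular elements. It determines a cameral cover, and $\fc\cong\ft^0$. The Higgs bundles with a given cameral cover form a gerbe banded by $\mT$. (No extra condition along the $R_\alpha$ is needed in the definition of $\mT$, since the coroots of $G$ are primitive.) In particular, a Higgs bundle can be twisted by a $\mT$-torsor.

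On the cameral cover, $E$ acquires a Borel reduction, hence a $T$-bundle, and twisting multiplies this $T$-bundle by the torsor. Its Chern class $c\in\Lambda\otimes H^2$ satisfies
\begin{equation}\label{shift}
\pi^*c_2(E)=-\tfrac12(c,c),\qquad r_\alpha(c)=c\mp\alpha\otimes[R_\alpha]
\end{equation}
for each simple reflection $r_\alpha$. The sign depends only on conventions.

\begin{lemma}\label{lem:gerbe}
There is a Higgs bundle on $Q$ with cameral cover $\widetilde Q$. It can be chosen invariant under the group $\mu_3$ which rescales $y$ and $a_4$.
\end{lemma}
\begin{proof}
Multiplication by $|W|$ on $H^2_{\textrm{\'et}}(Q,\mT)$ factors through the torsion group $H^2_{\textrm{\'et}}(\widetilde Q,T)$. So the class of the gerbe is torsion. It therefore comes from some $H^2(Q,\EE/N)$, which is zero. The isomorphism classes of Higgs bundles then form a torsor under $H^1_{\textrm{\'et}}(Q,\mT)$. This group is uniquely 3-divisible by Lemma \ref{lem:top}, so $\mu_3$ has a fixed point on the torsor.
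\end{proof}

We fix such a Higgs bundle. Restricting it to $P$ and twisting by $\xi\in JV$, we get a Higgs bundle $E_0=E_0(b,\xi)$ on $P$.

\subsection*{The bundle on $X$}
Each $\lambda\in\Lambda$ defines a line bundle $\of(\lambda)$ on the smooth locus of the family of surfaces pulled back to $\tP$. We normalize it to be trivial along $o$. It has degree zero on the curves $C_\ell$, so it defines a morphism
\[
s_\lambda\colon\tP\setminus\pi^{-1}Z\to\mA .
\]
These morphisms are additive in $\lambda$ and $W$-equivariant. Pulling back the Poincar\'e sheaf by them, we obtain line bundles $\mP_\lambda$ on $\tP\times_PX^\circ$, where $X^\circ=X\setminus f^{-1}Z$. Together they form a $W$-equivariant $T$-bundle $\mP$, trivialized along $P_0$.

At a point with stabilizer $W'$, the obstruction to the existence of a local equivariant section of $\mP$ lies in the finite group $H^1(W',T)$. It is constant along the connected fibres of $f$, and it vanishes on $P_0$. Hence the equivariant sections of $\mP$ form a torsor under the sheaf $\mT$ of $\tP\times_PX^\circ\to X^\circ$. We define $E=E(b,\xi)$ to be the twist of $f^*E_0$ by this torsor.

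\begin{lemma}\label{lem:local}
The $G$-bundle $E$ extends to $X$. The inclusion $f^*\ft^0\to\ad E$ is a subbundle at every point of $\mA$.
\end{lemma}
\begin{proof}
Let $U$ be a small neighbourhood of a smooth point of $\Delta$. Let $p\colon U'\to U$ be a double cover contained in $\tP$, ramified along $R_\alpha$. Choose a root $e_1$ with $(e_1,\alpha)=1$ and set $e_2=e_1-\alpha$. Then $e_1,e_2$ can be completed to a basis of $\Lambda$ by vectors $\lambda_3,\dots,\lambda_8$ orthogonal to $\alpha$. So the Levi subgroup of $\alpha$ is $GL_2\times(\CC^*)^6$.

Higgs bundles for $GL_2$ are direct images of line bundles, and the objects of a gerbe are locally isomorphic. Hence over $U\setminus Z$ the bundle $E$ is induced from the rank 2 bundle
\begin{equation}\label{rank2}
\mathcal K=p_*\mP_{e_1}
\end{equation}
and the line bundles $\mP_{\lambda_i}$, which descend to $X$. We will use this description again.

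Now let $U$ be centred at a point of $Z$. The total space of the surfaces over $U'$ has one ordinary double point, at which $\of(\lambda)$ has class $\pm(\lambda,\alpha)$ in the local class group $\ZZ$. So the $\of(\lambda_i)$ are invertible, and the $\mP_{\lambda_i}$ extend. The reflexive sheaf $\of(e_1)$ is locally the ideal of a plane, hence maximal Cohen--Macaulay. Its restriction to the family of curves is thus flat over $U'$, with torsion-free fibres of rank one. This extends $s_{e_1}$ to a morphism $U'\to X$.

The pullback of the Poincar\'e sheaf to $U'\times_PX$ is then maximal Cohen--Macaulay. Its direct image on the smooth variety $f^{-1}U$ is locally free and extends $\mathcal K$. Over $\mA$ this pullback is invertible, so $p_*\of\to End(\mathcal K)$ is a subbundle there.
\end{proof}

All of this can be done in the \'etale topology and in families. We will also need to know where the $s_\alpha$ vanish.

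\begin{lemma}\label{lem:zero}
Work over a subscheme of $\tP$ along which the surfaces have at most one node. Let $\Gamma$ be a family of integral curves in $|-kK_\Sigma|$, with $k=1$ or $2$, avoiding the nodes. For every root $\alpha$, the scheme where $\of(\alpha)|_\Gamma$ is trivial is cut out by the reduced curve $R_\alpha$.
\end{lemma}
\begin{proof}
Locally, choose a simultaneous resolution on whose fibres $-\alpha$ is not effective. On a fibre, restriction to an anticanonical curve gives $h^0(-K-\alpha)\leq1$. By Serre duality and Riemann--Roch, $H^0$ and $H^1$ of $\alpha+kK$ vanish for $k=1,2$. So, after any base change, every section of $\of(\alpha)|_\Gamma$ lifts to the surface. The scheme in question is therefore the one over which $\alpha$ is effective. By versality, this is the reduced reflection hyperplane, see \cite{bw}.
\end{proof}

\section{The computation}

Set $\mF=\ad E$. Our first result is the following.

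\begin{theorem}\label{thm:comp}
We have $c_2(E)=\frac13c_2(X)$. Hence $\mF$ is modular, with discriminant $9920\,c_2(X)$. Moreover $h^1(\mF)=h^3(\mF)=42$, and the other cohomology groups of $\mF$ vanish.
\end{theorem}

Both parts rely on the direct images of $\mF$, which we determine first.

\begin{proposition}\label{prop:direct}
We have $f_*\mF=\ft^0$, and there is an injection $R^1f_*\mF\hookrightarrow\ft^1$.
\end{proposition}
\begin{proof}
Locally over $P\setminus\Delta$ we have $\mF=f^*\ft^0\oplus\bigoplus_\alpha\mP_\alpha$. By Lemma \ref{lem:zero}, the $\mP_\alpha$ are acyclic on every fibre. So on this open set
\begin{equation}\label{generic}
f_*\mF=\ft^0,\qquad R^1f_*\mF=\ft^0\otimes\Omega^1_P=\ft^1.
\end{equation}

Next we note that the maps $s_\lambda$ are Lagrangian. Where $f$ is smooth, $\mA$ is a quotient of $T^*P$ with its canonical form. Thus $\lambda\mapsto s_\lambda^*\sigma_X$ is additive and equivariant. It defines an element of $H^0(\ft^2)$, which is zero by Lemma \ref{lem:top}.

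We claim that \eqref{generic} extends across a general point of $\Delta$, where $C_\ell$ is smooth. With the notation of \eqref{rank2}, we have $\mF=End(\mathcal K)\oplus\of^6\oplus\mF'$. The pullback of $\mF'$ by $p$ is filtered by the $\mP_\beta$ with $\beta\neq\pm\alpha$, up to line bundles from $U'$. Hence $Rf_*\mF'=0$, by Lemma \ref{lem:zero}.

By the same lemma, $s_{e_1}-s_{e_2}$ vanishes exactly to first order along $R_\alpha$. So $s_{e_1}$ embeds $U'$ in $\mA$ as a Lagrangian surface, with normal bundle $\Omega^1_{U'}$. The bundle $\mathcal K$ is the relative Fourier--Mukai transform of $\of_{U'}$, and this transform is an equivalence over $U$. Therefore, for $i=0,1$,
\[
R^if_*End(\mathcal K)\cong p_*\mathcal Ext^i_{\mA}(\of_{U'},\of_{U'})\cong p_*\Omega^i_{U'} .
\]
These isomorphisms are induced by $\Lie\mA\cong R^1f_*\of_X$ and by $\sigma_X$, so they agree with \eqref{generic} off $\Delta$. Since $\ft^i|_U=p_*\Omega^i_{U'}\oplus(\Omega^i_U)^6$, the claim follows.

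Thus $f_*\mF=\ft^0$ and $R^1f_*\mF=\ft^1$ outside a finite set. The first equality holds everywhere, as both sides are reflexive. Since $\ft^1$ is locally free, it remains to see that $R^1f_*\mF$ has no section supported at a point $\ell$. The fibre $X_\ell$ is cut out by a regular sequence of length two. So $\mathrm{Ext}^1(\of_{X_\ell},\mF)=0$ and $\mathrm{Ext}^2(\of_{X_\ell},\mF)=H^0(\mF|_{X_\ell})$. The spectral sequence $\mathrm{Ext}^i(\CC_\ell,R^jf_*\mF)\Rightarrow\mathrm{Ext}^{i+j}(\of_{X_\ell},\mF)$ now gives an exact sequence
\[
0\to\mathrm{Hom}(\CC_\ell,R^1f_*\mF)\to\ft^0\otimes\CC_\ell\to H^0(\mF|_{X_\ell}).
\]
The last map is injective by Lemma \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We first reduce $c_2(E)$ to two unknowns, and then evaluate it on two surfaces.

\subsubsection*{Step 1: $c_2(E)=a\,c_2(X)+a'L^2$ for some $a,a'\in\QQ$}
Complete $L$ to a basis $L,\theta$ of $\NS(X)_\QQ$. As $H^4(X,\QQ)=\Sym^2H^2(X,\QQ)$, the Hodge classes of degree 4 are spanned by $c_2(X)$, $L^2$, $L\theta$ and $\theta^2$.

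Let $\kappa\in H^1(T_X)$ correspond to $L\in H^1(\Omega_X^1)$ under $\sigma_X$. We claim that $E$ deforms to first order along $\kappa$. Let $A\in H^1(f^*T_P\otimes\mF)$ be the image of the Atiyah class of $E$ under $\Omega^1_X\cong T_X\to f^*T_P$. On a general fibre, $A$ restricts to the Atiyah class of $E|_{X_\ell}$, which vanishes because this bundle is flat. Since $R^1f_*\mF$ is torsion-free, $A$ comes from $H^1(P,T_P\otimes\ft^0)$. The obstruction along $\kappa$ is, up to sign, the product of $A$ with the hyperplane class in $H^1(\Omega^1_P)$. It comes from $H^2(P,\ft^0)=0$, and the claim follows.

So the contraction of $c_2(E)$ with $\kappa$ vanishes. This contraction is a derivation which kills $c_2(X)$. Up to a non-zero constant, it sends $\eta\in H^{1,1}$ to $q(L,\eta)\overline\sigma_X$. As $q(L)=0$ and $q(L,\theta)\neq0$, the coefficients of $L\theta$ and $\theta^2$ in $c_2(E)$ are zero.

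\subsubsection*{Step 2: the zero section}
On the Lagrangian plane $P_0$ we have $c_2(X)\cdot P_0=-3$ and $L^2\cdot P_0=1$. The bundles $E|_{P_0}$ and $E_0$ agree off $Z$, so they are isomorphic. Consider the class
\[
\rho=\frac12\sum_{\beta>0}\beta\otimes[R_\beta]\in\Lambda\otimes H^2(\tP,\QQ).
\]
A simple reflection $r_\alpha$ permutes the positive roots other than $\alpha$, so $r_\alpha(\rho)=\rho-\alpha\otimes[R_\alpha]$. By \eqref{shift}, the class $c$ of $E_0$ differs from $\pm\rho$ by a $W$-invariant class. There are no non-zero such classes, by Lemma \ref{lem:top}. Hence $c=\pm\rho$.

We compute $(\rho,\rho)$ from \eqref{plucker}. Over a node of $\Delta$ there are $|W|/4$ points. At each of them two curves $R_\beta$ with orthogonal roots cross. Over a cusp there are $|W|/6$ points. At each of them three curves $R_\beta,R_\gamma,R_{\beta+\gamma}$ cross pairwise transversally, and the three products of these roots are $-1,1,1$. From $\pi^*\Delta=2\sum_{\beta>0}R_\beta$ we get
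\[
\sum_{\beta>0}R_\beta^2=\Big(\frac{60^2}4-2\cdot\frac{1512}4-6\cdot\frac{168}6\Big)|W|=-24|W| .
\]
Therefore
\[
(\rho,\rho)=\frac14\Big(2\cdot(-24)+2\cdot\frac{168}6\Big)|W|=2|W| .
\]
By \eqref{shift} we obtain $c_2(E)\cdot P_0=-1$, that is $-3a+a'=-1$.

\subsubsection*{Step 3: a pencil}
Let $P_x\subset P$ be the pencil of curves through a general point $x\in S$. Its total space $S_x$ is the blow-up of $S$ at two points. The Abel--Jacobi map based at $x$ embeds $S_x$ in the smooth threefold $f^{-1}P_x$, whose canonical class is $L$. So the normal bundle of $S_x$ in $X$ has Chern roots $K-L$ and $L$, where $K=K_{S_x}$. We get $L^2\cdot S_x=0$ and
\[
c_2(X)\cdot S_x=c_2(S_x)-K^2+KL=26+2+2=30 .
\]

Let $\tP_x$ and $\widetilde S_x$ be the base changes by $\pi$. On $\widetilde S_x$ the class $c$ of $E$ is $c_1(\mP)\pm\rho$. Here $\rho$ is a multiple of the fibre and $\mP$ has degree zero on the fibres. By \eqref{roots},
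\[
(c,c)=\frac1{60}\sum_\alpha\mP_\alpha^2 .
\]
Moreover $\mP_\alpha$ restricts on $\widetilde S_x$ to $\of(\pm\alpha)$, up to a line bundle from $\tP_x$ which does not affect its square.

The surfaces $\Sigma_\ell$ with $\ell\in P_x$ form a pencil in $V$, whose base locus is a smooth elliptic curve $\Gamma$. On a small resolution of their total space over $\tP_x$, the relation $S\sim2H$ becomes
\[
\widetilde S_x\equiv2\big(\Gamma\times\tP_x+|W|\,\Sigma\big).
\]
We have $\alpha^2\cdot\Sigma=-2$. Also, $\alpha^2\cdot(\Gamma\times\tP_x)=-2d$, where $d$ is the degree of the map $\tP_x\to\Pic^0\Gamma$ defined by $\of(\alpha)$. By Lemma \ref{lem:zero},
\[
d=R_\alpha\cdot\tP_x=\frac{60\cdot|W|/2}{120}=\frac{|W|}4 .
\]
Hence $\mP_\alpha^2=-5|W|$ and $(c,c)=-20|W|$. By \eqref{shift}, $c_2(E)\cdot S_x=10$. This gives $a=\frac13$, and then $a'=0$ by Step 2.

\subsubsection*{Step 4: the cohomology}
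We now have $\ch_2(\mF)=-20c_2(X)$ and $\ch_4(\mF)=\frac23c_2(X)^2$. Since $c_2(X)^2=828$, Riemann--Roch gives
\[
\chi(\mF)=3\cdot248-\frac{20\cdot828}{12}+552=-84 .
\]
On the other hand, Proposition \ref{prop:direct} and Lemma \ref{lem:top} give $h^0(\mF)=0$ and
\[
h^1(\mF)\leq h^1(\ft^0)+h^0(\ft^1)=42 .
\]
As $\mF$ is self-dual, $\chi(\mF)=h^2(\mF)-2h^1(\mF)$. This forces $h^1(\mF)=42$ and $h^2(\mF)=0$.
\end{proof}

It remains to check stability.

\begin{lemma}\label{lem:stable}
For every K\"ahler class $\omega_0$ and all $N\gg0$, the bundle $\mF$ is slope-stable with respect to $\omega_0+NL$.
\end{lemma}
\begin{proof}
The kernel of $\lambda\mapsto s_\lambda$ is $W$-stable, so it is zero or of finite index. It is zero, because $s_\alpha$ vanishes along $R_\alpha$ but not identically, and so is not torsion. Hence on a general fibre $\mF$ is the sum of $\of^8$ and 240 distinct non-trivial flat line bundles.

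Let $\mG\subset\mF$ be a saturated subsheaf with $0<\operatorname{rk}\mG<248$. Its degree on a general fibre is a positive multiple of $q(c_1(\mG),L)$, which is therefore $\leq0$. Suppose that equality holds. Then $\mG$ restricts on a general fibre to a direct summand of $\mF$. As the monodromy is transitive on roots, this summand contains all the $\mP_\alpha$ or none of them. The orthogonal $\mG^\perp$ for the Killing form has the same first Chern class as $\mG$, so we may assume that it contains none.

Then $\mG=f^*\mG_0$ on $X^\circ$, for a non-zero subsheaf $\mG_0\subset\ft^0$. Since $\pi^*\ft^0\subsetneq\Lambda\otimes\of_{\tP}$, we have $\deg\mG_0\leq0$. In case of equality, $\pi^*\mG_0$ would be a constant $W$-stable subbundle, hence all of $\Lambda\otimes\of_{\tP}$, which is impossible.

So either $c_1(\mG)$ is a negative multiple of $L$, or $q(c_1(\mG),L)\leq-1$. The numbers $q(c_1(\mG),\omega_0)$ are bounded above independently of $\mG$. Hence $q(c_1(\mG),\omega_0+NL)<0$ for all $\mG$ once $N$ is large. By the Fujiki relation, this is stability.
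\end{proof}

\begin{corollary}\label{cor:all}
For every $(X',\omega)$ as in Theorem \ref{main}, there is a $G$-bundle on $X'$ with $\omega$-slope-stable adjoint bundle and with the invariants of Theorem \ref{thm:comp}.
\end{corollary}
\begin{proof}
By \cite{ver}, a stable bundle whose $c_1$ and $c_2$ are invariant under the quaternionic $SU(2)$ is hyperholomorphic. It is then stable on every fibre of the twistor line, and its cohomology groups have constant dimension. This applies to $\mF$. The Lie bracket of $\mF$ is a holomorphic section of a Hermite--Einstein bundle of degree zero, hence parallel. So on each fibre we get a bundle of Lie algebras of type $E_8$, that is, a $G$-bundle.

By Lemma \ref{lem:stable}, we can start from a K\"ahler class on $X$ orthogonal to no non-zero element of $\NS(X)$. Its twistor line contains a fibre with trivial Picard group, and so does the twistor line of $(X',\omega)$. These two fibres are joined by a chain of twistor lines meeting at manifolds with trivial Picard group, see \cite{huy}. On such manifolds stability does not depend on the K\"ahler class. We can therefore carry $E$ along the chain.
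\end{proof}

\begin{remark}
The value of $c_2$ was suggested by the recipe of \cite{fat}, applied to the rigid bundle $\mathcal E$ of rank 9 of \cite{og22}. This has $c_1=3h$ and discriminant $6c_2$. Since $SL_9/\mu_3\subset G$, the sum of $End^0(\mathcal E)$, $\bigwedge^3\mathcal E(-h)$ and the dual of the latter is the adjoint of a $G$-bundle with the same $c_2$ as ours. In particular $\chi(\bigwedge^3\mathcal E(-h))=-42$. More generally, a $G$-bundle with $c_2=\frac m3c_2(X)$ has $\chi(\ad)=744-1380m+552m^2$. Among integers, only $m=1$ makes this negative.
\end{remark}

\section{A singular symplectic model}

Fix a polarization $h$ on $X$ for which one of our bundles is stable. Let $M$ be the component containing it in the moduli space of $G$-bundles with $h$-slope-stable adjoint bundle, see \cite{gs}. It has dimension 42. Let $\mJ$ be the family of intermediate Jacobians $JV_b$ over a dense open subset of $B$. By Lemma \ref{lem:gerbe}, the construction is compatible with rescaling $y$. So $(b,\xi)\mapsto E(b,\xi)$ defines a rational map $\mJ\dashrightarrow M$.

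\begin{proposition}\label{prop:bir}
The map $\mJ\dashrightarrow M$ is birational.
\end{proposition}
\begin{proof}
Both sides have dimension 42, so it is enough to recover a general $(b,\xi)$ from $E$. By Proposition \ref{prop:direct}, $\fc$ is the image of $f^*f_*\mF\to\mF$. Thus $E$ determines the cameral cover, its branch curve $\Delta$, and the dual curve $D$.

The curve $a_4=0$ is the only quartic through the 24 cusps of $D$. Suppose that $(a_4,a_6)$ and $(a_4,a_6')$ give the same $D$. Then $a_6^2-c^2a_6'^2$ is a constant multiple of $a_4^3$ for some $c\in\CC^*$. This multiple is zero, because $a_4^3$ has no factor of degree 6, and it follows that $a_6'=\pm a_6$. So $D$ determines the right hand side $F(y)$ of \eqref{V}, up to a scalar and a substitution $y\mapsto uy+g_2(x)$.

The new polynomial must again have constant term $f_6$. This means that $g_2(f_4+f_2g_2+f_0g_2^2)$ is a constant multiple of $f_6$. As $f_6$ and $f_4$ are irreducible, $g_2=0$. Hence $E$ determines $b$.

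Finally, an isomorphism $E(b,\xi)\cong E(b,\xi')$ induces an equivariant automorphism of the cameral cover, which is a central element $\pm1$ of $W$. It is not $-1$, since $\mP\not\cong\mP^{-1}$ on a general fibre. Restricting to $P_0$, we get $\xi=\xi'$.
\end{proof}

The following result completes the proof of Theorem \ref{main}.

\begin{theorem}\label{thm:model}
The variety $\mJ$ is birational over $B$ to a projective, $\QQ$-factorial, terminal, primitive symplectic variety $\overline M$, with a Lagrangian fibration $\overline M\to B$. One has $b_2(\overline M)\geq24$, and $\overline M$ is not birational to any hyperk\"ahler manifold.
\end{theorem}
\begin{proof}
The chart $f_0=1$ identifies $\{f_0\neq0\}\subset B$ with $\CC^{21}/\mu_3$, and $\mu_3$ acts freely away from the origin. Let $\widetilde U\subset\CC^{21}$ be the open set where $V_b$ is smooth. It contains the origin. Let $\HH$ be the local system $H^3(V_b,\QQ)$.

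The complement of $\widetilde U/\mu_3$ in $B$ is the union of $\Gamma_0=\{f_0=0\}$ and the discriminant $\Gamma_1$. The latter is irreducible: singular points have $w=0$, $x\neq0$ and $y\neq0$, and each such point imposes four independent affine-linear conditions.

At a general point of either divisor, $V_b$ has a single singular point, off $S$. Let $t$ be a local equation of the divisor. Along $\Gamma_1$ the family is locally $z_1^2+\dots+z_4^2=t$. Indeed this holds in the space of all sextics, and $f_6$ is general. Along $\Gamma_0$, the chart $y=1$ of \eqref{V} shows that the family is locally the quotient of the same one by $z\mapsto-z$. In both cases $V_b$ has a crepant resolution $V_b'$, which varies smoothly along the divisor: an analytic small resolution for $\Gamma_1$, and the blow-up for $\Gamma_0$. For smooth $V_b$ we set $V_b'=V_b$.

\subsubsection*{Step 1: periods}
Let $\Omega_b$ be the 3-form on $V_b$ with a simple pole along $S$ and residue $\sigma_S$. Its residue is constant. So its Gauss--Manin derivative is a map
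\[
\tau\colon T_b\widetilde U\to F^2H^3(V_b)=H^{2,1}(V_b).
\]
As in \cite{mk}, $\tau$ is the Kodaira--Spencer map with values in $H^1(T_{V_b}(-S))$, followed by the isomorphism given by contraction with $\Omega_b$. The same holds for the families $V_b'$ along $\Gamma_0$ and $\Gamma_1$.

In all three cases the Kodaira--Spencer map is injective. To see this, suppose that a variation $\dot F$ of the equation has zero class on the smooth locus of $V_b$. There $H^1(\of(-2))=0$. By the normal and Euler sequences, $\dot F$ is the derivative of $w^2-F$ along a vector field $cy\partial_y+y\,g_1(x)\partial_w$. As $\dot F$ does not involve $w$, we have $g_1=0$. So $\dot F$ is a rescaling of $y$, and it is zero in $T_bB$. In particular, $\tau$ is an isomorphism on all of $\widetilde U$.

Now let $b_0$ be a general point of $\Gamma_i$, and let $\delta_1$ be the vanishing cycle, which is $S^3$ or $\mathbb{RP}^3$. Since $\Omega_b$ generates the canonical sheaf near the singular point, $u_1=\int_{\delta_1}\Omega_b$ equals $t$ times a unit. As $du_1=\int_{\delta_1}\tau$, the class of $\delta_1$ in $H_3(V_b,\QQ)$ is non-zero.

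Extend $\delta_1$ to a basis $\delta_1,\dots,\delta_{21}$ of a Lagrangian subspace. We may take $\delta_2,\dots,\delta_{21}$ disjoint from $S$ and from the Milnor fibre. They then span a Lagrangian subspace of $H_3(V'_{b_0},\QQ)=\delta_1^\perp/\delta_1$. The periods $u_j=\int_{\delta_j}\Omega_b$ are holomorphic at $b_0$.

A vector killed by all the $du_j$ is tangent to $\Gamma_i$, and its image in $H^{2,1}(V'_{b_0})$ has zero periods on a rational Lagrangian subspace. This image vanishes by the Hodge--Riemann relations, so the vector is zero. Hence \emph{$u_1,\dots,u_{21}$ are local coordinates on $B$ at $b_0$}.

The local monodromy is a Picard--Lefschetz transformation along $\delta_1$, so the $\delta_j$ form a frame of the Lie algebra of the N\'eron model of $\mJ$. We conclude that $\tau$ extends across $b_0$ as an isomorphism onto the dual of this Lie algebra.

\subsubsection*{Step 2: the symplectic form}
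Let $Y$ be a smooth projective model of $\mJ$, and $U_1\subset B$ a small Zariski open set. We have an extension of admissible variations of mixed Hodge structure
\[
0\to\HH\to H^3(V_b\setminus S)\to T_S(-1)\to0 .
\]
Its connecting map $T_S\to H^1(U_1,\HH(1))$ is a morphism of mixed Hodge structures \cite{sai}, and it sends $\sigma_S$ to the class of $\tau$. The target is a direct summand of $H^2(\mJ|_{U_1},\QQ)$. By strictness, $[\tau]$ is the class of a holomorphic 2-form $\sigma$ on $Y$, and $\sigma$ vanishes on the fibres.

Contraction with $\sigma$ defines a map $\tau'\colon T_bB\to H^{2,1}(V_b)$ with $[\tau']=[\tau]$. On a general complete curve in $B$, both $\tau$ and $\tau'$ are holomorphic 1-forms with values in the extended Hodge bundle. Such forms inject into cohomology \cite{zuc}, so $\tau'=\tau$.

The form $\sigma$ is closed, and it vanishes on the zero section because $B$ is rational. Therefore, in the fibre coordinates $\zeta_j$ given by the frame $\delta_j$, we have
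\[
\sigma=\sum_j du_j\wedge d\zeta_j .
\]
By Step 1, $\sigma$ is non-degenerate over $\widetilde U$, and on the identity component of the N\'eron model over the general points of $\Gamma_0$ and $\Gamma_1$. The form $\sigma^{21}$ is invariant under translations, so it does not vanish on the other components either.

\subsubsection*{Step 3: the model}
Let $\mJ^\circ$ be the quotient by $\mu_3$ of the family of intermediate Jacobians over $\widetilde U$. As $\tau$ is equivariant, $\mu_3$ has a finite, non-empty set of fixed points, all lying over the origin. They give isolated symplectic quotient singularities, which are terminal and $\QQ$-factorial.

Choose a projective compactification $Y'\to B$ of $\mJ^\circ$ with no other singular points. The divisor $K_{Y'}=\operatorname{div}(\sigma^{21})$ is effective and disjoint from $\mJ^\circ$. By Step 2, over every prime divisor of $B$ there is a divisor along which $\sigma^{21}$ does not vanish. This divisor appears on $Y'$, since divisors exceptional over $Y'$ have positive discrepancy. So $K_{Y'}$ is very exceptional over $B$.

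By \cite[Theorem 1.8]{bir}, a minimal model program over $B$ terminates and contracts it entirely. This program does not modify $\mJ^\circ$. The result $\overline M\to B$ is $\QQ$-factorial and terminal, and $\sigma^{21}$ has no zeros on it. Thus $\overline M$ is a symplectic variety with a Lagrangian fibration, and it is singular.

\subsubsection*{Step 4: invariants}
The total space $\mathcal V$ of the family $V_b$ over $\CC^{21}$ is smooth. It is the union of $S\times\CC^{21}$, of $o\times\CC^{21}$, and of an affine bundle over the open set $\{x\neq0,\ y\neq0\}$ of $\PP(1,1,1,2,3)$. So all constituents of $H^*(\mathcal V)$ are of Tate type, except for one copy of $T_S$.

By the global invariant cycle theorem, $\HH$ has no invariants. Its monodromy over $\widetilde U$ is generated by conjugate transvections, so $\HH$ is absolutely irreducible. It follows that $h^{1,0}(Y)=0$, and that the invariants of $\bigwedge^2\HH$ are spanned by the polarization. Hence $H^{2,0}(Y)$ injects into the pure part of $H^1(U_1,\HH(1))$. This is a subquotient of $H^4(\mathcal V)(1)$, so $h^{2,0}(Y)=1$ and $\overline M$ is primitive.

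By Step 2, the transcendental part of $H^2(Y,\QQ)$ is $T_S$. The same holds for $\overline M$, which is $\QQ$-factorial with rational singularities.

The monodromy around $\Gamma_0$ is $\gamma\mapsto\gamma\pm2\langle\gamma,\delta_1\rangle\delta_1$, with $\delta_1=[\mathbb{RP}^3]\neq0$. Hence the N\'eron model has disconnected fibres over $\Gamma_0$. By Step 2 and terminality, $\overline M$ has at least two prime divisors dominating $\Gamma_0$. One of them, an ample class and the pullback of $\of_B(1)$ are linearly independent. So $b_2(\overline M)\geq21+3=24$.

Finally, birational projective $\QQ$-factorial terminal primitive symplectic varieties are locally trivially deformation equivalent \cite[Theorem 6.16]{bl}. As $\overline M$ is singular, it has no hyperk\"ahler birational model.
\end{proof}

Lemma \ref{lem:stable} provides polarizations $h$ of infinitely many degrees. For each of them we have the following consequence.

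\begin{corollary}\label{cor:generic}
Let $(X',h')$ be a very general polarized deformation of $(X,h)$. The moduli space of stable modular $G$-bundles on $X'$ has a component of dimension 42 which is not birational to any hyperk\"ahler manifold.
\end{corollary}
\begin{proof}
Since $H^2(\mF)=0$, the relative moduli space is smooth over the base at $E$. So $M$ occurs with multiplicity one in a degeneration of a 42-dimensional component $M'$ for $X'$. Suppose that $M'$ is birational to a hyperk\"ahler manifold. After a base change, $M$ is then birational to a component of the central fibre in a projective degeneration of hyperk\"ahler manifolds.

As $M$ is not uniruled, by \cite[Theorem 0.1]{klsv} this degeneration has a smooth hyperk\"ahler filling after a further base change. Divisors exceptional over a smooth space are uniruled, so $M$ is birational to the new central fibre. This contradicts Theorem \ref{thm:model}.
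\end{proof}

\begin{remark}
The variety of \cite{llx} also has dimension 42 and $b_2\geq24$, and it is fibred over the same weighted projective space. When a cubic fourfold degenerates to the secant variety of the Veronese surface, a double plane appears in the limit. We expect the cubic fivefolds containing it to give rise in the same way to the threefolds \eqref{V}. This would make $\overline M$ a deformation of that variety, and would answer a version of the question in \cite{bc}.
\end{remark}

\end{document}
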